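\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corollary}[propo]{Corollary}
\newtheorem{claim}[propo]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[propo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bn}{\mathbf n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}

\begin{document}

\title[Tangent cones with singular links]{Uniqueness of tangent cones
with quadratic singularities in the link}
\author{Claude}
\date{Autonomous unpublished manuscript}

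\begin{abstract}
We consider stationary integral varifolds of codimension one and dimension
between four and seven which are cycles mod $2$. We prove that a multiplicity
one tangent cone is unique whenever its link has finitely many singular points,
each modelled on a quadratic cone. The cone need not be a cylinder, and no
integrability, stability or minimizing property is assumed. The proof rests on
a one-sided \L ojasiewicz--Simon inequality for the area at a singular minimal
hypersurface, where the usual two-sided inequality can fail.
\end{abstract}

\maketitle

\section{Introduction}

We study a minimal hypersurface near a point at which a tangent cone has
non-isolated singularities. Let $V$ be a stationary integral $(n+1)$-varifold
near the origin of $\R^{n+2}$. Along any sequence of scales tending to zero, a
subsequence of the dilations of $V$ converges to a minimal cone $\bC$. It is a
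long-standing open problem whether $\bC$ is independent of the sequence. We
address the case in which the link $\Sigma=\bC\cap S^{n+1}$ has isolated
singularities of the simplest kind, namely those modelled on the
\emph{quadratic cones}
\[
 C_{p,q}=\{(x',x'')\in\R^{p+1}\times\R^{q+1}: q|x'|^2=p|x''|^2\},
\]
where $p,q\ge1$ and $p+q=n-1$.

For smooth links of multiplicity one, uniqueness was proved by Allard \& Almgren
\cite{AA} under the assumption that all Jacobi fields are integrable, and by
Simon \cite{Si83} without that assumption. Much less is known for singular
links. Simon \cite{Si93,Si94} treated cylinders $C\times\R^k$ under
integrability conditions; in \cite{Si94} the cone $C$ is strictly stable and
strictly minimizing. The non-integrable cylinders $C_{3,3}\times\R$ and
$C_{2,4}\times\R$ are due to Sz\'ekelyhidi \cite{Sz} and to Firester, Tsiamis \&
Wang \cite{FTW}. Very recently Lihn \cite{Lihn} treated $C_{3,3}\times\R^k$, and
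Huang \& Zhao \cite{HZ} completed the case $C_{p,q}\times\R^k$ for all
area-minimizing $C_{p,q}$. For special Lagrangians, Collins \& Li \cite{CL}
considered integrable cylinders, and Li \cite{Li} considered integrable links
with double points subject to a combinatorial condition. Each of these results
on singular links either assumes integrability or concerns particular cylinders,
whose Jacobi fields are explicit. In the dimensions considered here, we know of
no counterpart of \cite{Si83} for a class of singular links with arbitrary
Jacobi fields.

The tool introduced in \cite{Si83} is the \L ojasiewicz--Simon inequality. For
hypersurfaces $S$ close to a smooth closed minimal hypersurface $\Sigma$, it
reads
\begin{equation}\label{LS}
 \bigl||S|-|\Sigma|\bigr|^{1-\theta}\le C\|H_S\|_{L^2}
 \quad\text{for some }\theta\in(0,1/2],
\end{equation}
where $|S|$ is the area and $H_S$ is the mean curvature. In particular, all
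minimal hypersurfaces near $\Sigma$ have the same area. This is false for
singular $\Sigma$. Hsiang's minimal hyperspheres in $S^4$ \cite{Hs} converge to
the suspension of the Clifford torus (see also \cite{CLW}), and their areas are
eventually smaller than that of the limit (see Corollary \ref{C:area} below).

We shall prove that, for $3\le n\le6$, the upper bound for $|S|-|\Sigma|$
survives, and that this suffices for uniqueness. There are two main points.
Firstly, quadratic cones are unstable in these dimensions. A minimal
hypersurface which smooths such a cone oscillates around it, and the oscillation
makes a suitably renormalized area strictly negative. Secondly, the same
instability makes it an overdetermined problem to deform $\Sigma$ while keeping
its singularities. The Lyapunov--Schmidt reduction therefore produces Lagrange
multipliers in addition to the reduced area. We prove a \L ojasiewicz inequality
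involving these multipliers. It shows that degenerate Jacobi fields contribute
less area than any neck removes.

The scheme of following a graph down to a stopping radius and extracting a neck
there is familiar from \cite{Sz,CL,Li,HZ}. Our analysis of the necks follows the
idea of Mazet \cite{Ma}, who classified smooth minimal hypersurfaces asymptotic
to quadratic cones by reflection. To allow singularities we use the moving plane
method of Haslhofer, Hershkovits \& White \cite{HHW}.

Section \ref{S:pre} contains notation and background, and Section \ref{S:main}
contains the statements of our results. Necks are analysed in Section
\ref{S:neck}. The one-sided inequality is proved in Section \ref{S:ineq}, and
uniqueness is deduced from it in Section \ref{S:uniq}. The appendices give the
finite-dimensional inequality and an example which is not a cylinder.

\section{Preliminaries}\label{S:pre}

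Throughout the paper, $3\le n\le 6$.

\subsection{Varifolds}
We refer to \cite{Al72} for the compactness and regularity theorems. An integral
varifold is \emph{cyclic mod $2$} if the associated flat chain mod $2$ has no
boundary. This holds for smooth properly embedded hypersurfaces and for reduced
boundaries of sets. It passes to limits with locally bounded mass and first
variation \cite{Wh}.

For a stationary integral $(n+1)$-varifold $V$ in a ball of $\R^{n+2}$ centred
at $0$, put
\[
 \Theta_V(t)=(n+1)e^{-(n+1)t}\|V\|(B_{e^t}).
\]
For a cone this is the area of the link. Let $\tilde V$ be the image of $V$ in
the Riemannian product $\R\times S^{n+1}$ under
$X\mapsto(t,y)=(\log|X|,X/|X|)$. Denote its unit normal by $\bn$, and put
$\bn_t=\langle\bn,\partial_t\rangle$. Then $\tilde V$ is stationary for the area
with weight $e^{(n+1)t}$, that is,
\begin{equation}\label{stat}
 \int\dv_TX\,d\tilde V=-(n+1)\int \bn_t\langle\bn,X\rangle\,d\|\tilde V\|
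\end{equation}
for compactly supported vector fields $X$. The identities behind the
monotonicity formula become
\begin{align}
 \int_{t_1}^{t_2}\Theta_V\,dt&=\int_{\{t_1<t<t_2\}}(1-\bn_t^2)\,d\|\tilde V\|,
 \label{mono1}\\
 \Theta_V(t_2)-\Theta_V(t_1)&=(n+1)\int_{\{t_1\le t<t_2\}}\bn_t^2\,d\|\tilde V\|.
 \label{mono2}
\end{align}

\subsection{Quadratic cones}
In our range of $n$ there are six quadratic cones up to congruence, and direct
computation shows that their densities are at most $\pi/2<2$. The link $Y$ of
$C_{p,q}$ is a product of round spheres, and its Laplacian has eigenvalues
\[
 \mu=(n-1)\Bigl(\frac{i(i+p-1)}p+\frac{j(j+q-1)}q\Bigr),\qquad i,j\ge0 .
\]
The degrees $\gamma$ of the homogeneous Jacobi fields (the \emph{indicial
roots}) solve $\gamma^2+(n-2)\gamma+n-1=\mu$. For $\mu=0$ they are
\[
 \gamma_*\pm \mathrm i\,\omega,\qquad \gamma_*=1-\frac n2,\qquad
 \omega^2=n-1-\frac{(n-2)^2}4>0 .
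\]
The only roots with real part in $(\gamma_*,1]$ are $0$ and $1$. The
corresponding Jacobi fields are generated by translations and by rotations,
respectively.

\subsection{Singular links and weighted spaces}
Our standing assumption on the link is the following.
\begin{enumerate}
\item[(H)] $\Sigma\subset S^{n+1}$ is compact, and $\Sigma'=\Sigma\setminus Z$
is a smooth embedded minimal hypersurface for some finite non-empty set
$Z\subset\Sigma$. At each $z\in Z$, some tangent cone $C_z$ of $\Sigma$ is a
quadratic cone with multiplicity one.
\end{enumerate}
Since $S^{n+1}\setminus Z$ is simply connected, $\Sigma'$ has a unit normal
$\nu$. Let $r:\Sigma'\to(0,1/2]$ be smooth and equal to the distance from $Z$
near $Z$. Quadratic cones are integrable. Hence, by \cite{AA,AS}, there is
$\beta\in(0,1)$ such that near $z$, in normal coordinates, $\Sigma$ is the
normal graph over $C_z$ of a function whose $m$-th derivatives are
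$O(r^{1+\beta-m})$. We decrease $\beta$ so that $(1,1+\beta]$ contains no
indicial root.

For small $\vep_1>0$, the normal geodesic segments of half-length $\vep_1r(x)$
centred at the points $x\in\Sigma'$ are disjoint. We extend $r$ to a continuous
function $S^{n+1}\to[0,1/2]$ which is constant on these segments and comparable
to the distance from $Z$.

Let $\cC^m_\gamma$ be the space of functions on $\Sigma'$ whose scale-invariant
$C^{m,1/2}$ norm near each point $x$ is at most $Cr(x)^\gamma$. Its norm is
denoted by $\|\cdot\|_{m,\gamma}$. We also write
\[
 |v|_1=r^{-1}|v|+|\nabla v| ,
\]
and we use the same notation on cones, with $r=|x|$.

Let $L=-\Delta-|\mathrm{II}|^2-n$ be the Jacobi operator of $\Sigma'$. We call
$\gamma$ \emph{regular} if it is not the real part of an indicial root of any
$C_z$. We use two standard facts \cite{LM,MP}.
\begin{enumerate}
\item[(F1)] For regular $\gamma$, the operator
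$L:\cC^2_\gamma\to\cC^0_{\gamma-2}$ is Fredholm, and its range has a complement
spanned by functions in $C_c^\infty(\Sigma')$.
\item[(F2)] Let $\gamma<\gamma'\le\gamma+\beta$ be regular, $w\in\cC^2_\gamma$
and $Lw\in\cC^0_{\gamma'-2}$. Then near each $z$ the function $w$ is the sum of
an element of $\cC^2_{\gamma'}$ and of homogeneous Jacobi fields of $C_z$ with
degrees of real part in $(\gamma,\gamma')$.
\end{enumerate}

Let $\mathfrak k_z\subset\mathfrak{so}(n+2)$ be spanned by the infinitesimal
transvections at $z$ and by the infinitesimal rotations of $T_zS^{n+1}$ which
mix the two factors defining $C_z$. Put $\mathfrak k=\bigoplus_z\mathfrak k_z$.
Choose smooth cut-off functions $\zeta_z$ on $S^{n+1}$ with disjoint supports,
equal to $1$ near $z$ and constant on the normal segments. For
$\tau\in\mathfrak k$ put
\[
 J_\tau(x)=\sum_z\zeta_z(x)\langle\tau_zx,\nu(x)\rangle,\qquad
 \cD=\{J_\tau+u:\tau\in\mathfrak k,\ u\in\cC^2_{1+\beta}\}.
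\]
Near $z$, the function $J_\tau$ is a Jacobi field. Its leading terms run through
the homogeneous Jacobi fields of $C_z$ of degrees $0$ and $1$. Thus
$\cD\cong\mathfrak k\times\cC^2_{1+\beta}$.

\begin{propo}\label{P:lin}
There are $\psi\in C_c^\infty(\Sigma';\R^k)$ and
$\chi\in C_c^\infty(\Sigma';\R^l)$, for some $k,l\ge0$, such that
\begin{equation}\label{iso}
 (w,b)\mapsto\Bigl(Lw-b\cdot\chi,\ \int w\psi\Bigr)
\end{equation}
is an isomorphism from $\cD\times\R^l$ onto $\cC^0_{\beta-1}\times\R^k$.
Moreover, for each $\gamma\in(\gamma_*,0)$,
\begin{equation}\label{apriori}
 \|w\|_{2,\gamma}+|b|\le C_\gamma\|Lw+b\cdot\chi\|_{0,\gamma-2}
 \quad\text{if } w\in\cC^2_\gamma,\ \int w\psi=0 .
\end{equation}
\end{propo}

\begin{proof}
By (F1), $L:\cD\to\cC^0_{\beta-1}$ is Fredholm. Let the components of $\chi$
form a basis of a complement of its range. Let those of $\psi$ be dual to a
basis of its kernel. This gives the first assertion.

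Now let $w\in\cC^2_\gamma$ and $Lw\in\cC^0_{\beta-1}$. Apply (F2) repeatedly,
subtracting a suitable $J_\tau$ when the weight crosses $0$ and when it crosses
$1$. We find $w\in\cD$. Therefore the map \eqref{iso}, regarded as an operator
$\cC^2_\gamma\times\R^l\to\cC^0_{\gamma-2}\times\R^k$, is injective. It has
closed range by (F1), and \eqref{apriori} follows.
\end{proof}

The space $\cD$ does not depend on the cut-off functions. We may therefore
assume that each $\zeta_z$ vanishes near the supports of $\psi$ and $\chi$.

\subsection{A Hopf lemma for varifolds}
A point of a stationary integral $n$-varifold in $\R^{n+1}$ is \emph{tame} if
every tangent cone there is smooth and of multiplicity one outside an
$\cH^{n-1}$-null set.

\begin{propo}[{\cite[Theorem 3.1 and Corollary 3.2]{HHW}}]\label{P:Hopf}
Let $M_1,M_2$ be stationary integral $n$-varifolds in a ball of $\R^{n+1}$
centred at $y$, and let $y$ be a tame point of both.
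\begin{enumerate}
\item[\rm(i)] The regular sets $\reg M_1$ and $\reg M_2$ are not disjoint.
\item[\rm(ii)] Suppose that they are disjoint in an open half-space $\mathbb H$
with $y\in\partial\mathbb H$, and that $\partial\mathbb H$ is not the tangent
cone of either varifold at $y$. Then $M_1$ and $M_2$ are smooth at $y$, with
distinct tangent planes.
\end{enumerate}
\end{propo}

\subsection{A \L ojasiewicz inequality with multipliers}
The next lemma is proved in Appendix \ref{A:loj}. For $l=0$ it is the classical
gradient inequality.

\begin{lemma}\label{L:loj}
Let $f$ and $g$ be real analytic near $0\in\R^k$, with values in $\R$ and $\R^l$
respectively. Assume $f(0)=0$, $\nabla f(0)=0$ and $g(0)=0$. Then there are
$\kappa>1$ and $C$ such that, for all small $(\xi,a)\in\R^k\times\R^l$,
\[
 \bigl|f(\xi)+\tfrac12a\cdot g(\xi)\bigr|\le
 C\Bigl(\bigl|\nabla_\xi\bigl(f+a\cdot g\bigr)(\xi)\bigr|+|a|^2+|g(\xi)|^2
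 \Bigr)^{\kappa}.
\]
\end{lemma}

\section{Main results}\label{S:main}

In this section $\Sigma$ satisfies (H), and $\bC$ is the cone over $\Sigma$ with
multiplicity one.

\begin{theorem}[Uniqueness of the tangent cone]\label{T:uniq}
Let $3\le n\le6$. Let $V$ be a stationary integral $(n+1)$-varifold near
$0\in\R^{n+2}$ which is cyclic mod $2$. If $\bC$ is a tangent cone of $V$ at
$0$, then it is the only one. Moreover, there is $\alpha=\alpha(\Sigma)>0$ such
that
\[
 \Theta_V(t)-|\Sigma|=O(|t|^{-1-\alpha})\quad\text{as }t\to-\infty .
\]
\end{theorem}

The cylinders $C_{p,q}\times\R$ with $p+q\le5$ satisfy the hypothesis, with
$\#Z=2$. They are not the only examples (see Appendix \ref{A:ex}).

\begin{propo}\label{P:ex}
There is $\Sigma\subset S^4$ satisfying {\rm(H)} with exactly six singular
points. In particular, the cone over $\Sigma$ is not a cylinder.
\end{propo}

Theorem \ref{T:uniq} is a consequence of the following substitute for
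\eqref{LS}. By \eqref{mono2}, the difference on the right of \eqref{main} plays
the role of $\|H_S\|_{L^2}^2$.

\begin{theorem}[One-sided \L ojasiewicz--Simon inequality]\label{T:LS}
There are $\sigma\in(0,1/10]$ and a neighbourhood $\cN$ of $\bC$, in the space
of varifolds in $B_3$, such that
\begin{equation}\label{main}
 \Theta_V(0)-|\Sigma|\le\bigl(\Theta_V(1)-\Theta_V(-1)\bigr)^{(1+\sigma)/2}
\end{equation}
for every stationary integral varifold $V\in\cN$ which is cyclic mod $2$.
\end{theorem}

\begin{corollary}\label{C:area}
Let $W$ be a stationary integral $n$-varifold in $S^{n+1}$ which is cyclic mod
$2$ and sufficiently close to $\Sigma$. Then its area is at most $|\Sigma|$. The
inequality is strict unless $W$ has exactly $\#Z$ singular points.
\end{corollary}

\begin{remark}
(i) Corollary \ref{C:area}, applied to Hsiang's hyperspheres, shows that the
left side of \eqref{main} cannot be replaced by its absolute value.

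(ii) The proof needs $\omega^2>0$, that is, $n\le6$. We make no claim about
links with stable or non-quadratic singularities, or about higher multiplicity.
The mod $2$ hypothesis serves only to exclude triple junctions in the next
lemma.
\end{remark}

The sign in \eqref{main} comes from the following lemma. Let $C=C_{p,q}$, and
let $F^C$ be the area integrand for normal graphs over $C$. Suppose that an
$n$-varifold $M$ in $\R^{n+1}$ coincides, outside a compact set, with the
multiplicity one normal graph of a function $w$ on the end of $C$. For large
$R$, let $M^R$ be $M$ with the graph over $\{r>R\}$ removed. Put
\begin{equation}\label{ER}
 \cE_R(M)=|M^R|-|C\cap B_R|
 -\frac12\int_{C\cap\partial B_R}w\,F^C_{\nabla w}\cdot\partial_r ,
\end{equation}
where $F^C_{\nabla w}$ is the derivative of $F^C$ in the gradient variable,
evaluated on $w$.

\begin{lemma}[Necks have negative renormalized area]\label{L:neck}
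Let $M$ be as above, and let it be stationary, integral and cyclic mod $2$.
Assume that $|w|_1=O(r^{-n/2+\sigma})$ with $\sigma\le1/10$. Then
$\cE(M)=\lim_{R\to\infty}\cE_R(M)$ exists, $\cE(M)\le0$, and $\cE(M)=0$ only if
$M=C$.
\end{lemma}

\section{Proof of Lemma \ref{L:neck}}\label{S:neck}

We identify $M$ with its support. By monotonicity, all densities of $M$ are less
than $2$. An iterated tangent cone which splits off $\R^{n-1}$ consists of an
even number of half-planes, and this number is less than four. Hence the cone is
a multiplicity one plane. The same is then true of cones which split off
$\R^{n-2}$, since the link of their cross-section is a smooth closed geodesic.
By dimension reduction, $M$ and its tangent cones have singular sets of
dimension at most $n-3$. In particular, every point of $M$ is tame.

Each component of $\reg M$ is therefore stationary, hence unbounded. As $M$ has
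one end, $\reg M$ is connected. It stays connected after removal of a closed
$\cH^{n-1}$-null set. By analyticity we obtain:
\begin{enumerate}
\item[($*$)] if $M$ agrees with $C$, or with a congruent copy of $M$, near a
common regular point, then the two agree everywhere.
\end{enumerate}

\begin{claim}
For large $r$, the function $w$ depends only on $r$.
\end{claim}

\begin{proof}
Let $P=q|x'|^2-p|x''|^2$. For $x\in C$ and a suitable orientation of the normal
$\nu_C$, we have $P(x+s\nu_C)=2\sqrt{pq}\,rs+(q-p)s^2$. Extend the function
$2\sqrt{pq}\,rw+(q-p)w^2$ constantly along the normals, and multiply it by a
cut-off function of degree zero. This gives a function $\varphi$ with
\[
 M\subset\{P=\varphi\}\ \text{ outside a ball},\qquad
 |\nabla\varphi|=O(|x|^{1-n/2+\sigma})\to0 .
\]

Fix a unit vector $e\in\R^{p+1}\times\{0\}$. By a \emph{pair} we mean two
distinct points $x$ and $\tilde x=x+se$ of $M$. Its \emph{height} is
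$m=\frac12(x+\tilde x)\cdot e$. Then $P(\tilde x)-P(x)=2qsm$. If $|x|$ is large,
so is $|x''|$, and the whole segment from $x$ to $\tilde x$ is far from the
origin. Thus $2q|m|\le\sup|\nabla\varphi|$, where the supremum is taken over
this segment. It follows that, for each $m_0>0$, the pairs of height at least
$m_0$ lie in a bounded set.

Suppose that the supremum $m_*$ of all heights is positive. Let $M^*$ be the
reflection of $M$ in the plane $\Pi=\{x\cdot e=m_*\}$. The pairs of height $m_*$
are bounded, so $M^*\ne M$.

We first show that $M\cap M^*\subset\Pi$. Let $y\notin\Pi$ be a regular point of
both. For small $s>0$, the translate $M^*+se$ is disjoint from $M$ near $y$,
because an intersection would give a pair of height $m_*+s/2$. Letting
$s\to0$, we see that $M^*$ lies weakly on one side of $M$ near $y$. The strong
maximum principle and ($*$) give $M=M^*$, which is false. Hence the regular sets
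are disjoint off $\Pi$. Proposition \ref{P:Hopf}(i) now gives
$M\cap M^*\subset\Pi$.

Take a convergent sequence of pairs with heights tending to $m_*$. By what we
have just shown, both points converge to the same $y\in M\cap\Pi$. Hence, near
$y$, $M$ is not a smooth hypersurface transverse to $e$. By Allard's theorem,
$\Pi$ is then not the tangent cone of $M$ or $M^*$ at $y$. Proposition
\ref{P:Hopf}(ii) shows that $M$ is smooth at $y$ and that $T_yM$ is not
invariant under the reflection. This means that $e\notin T_yM$, a
contradiction.

Applying the result to $e$ and $-e$, we find that all pairs have height zero.
Since $e$ is arbitrary, any two points of $M$ with the same $x''$ have the same
$|x'|$. When $|x''|$ is large, every ray $\{(s\theta,x''):s>0\}$ with
$\theta\in S^p$ meets $M$. So the end of $M$ is $O(p+1)$-invariant. In the same
way it is $O(q+1)$-invariant.
\end{proof}

For a radial function $w$ we have $F^C=\Lambda(w/r)\sqrt{1+w'^2}$, where
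\[
 \Lambda(s)=\bigl(1+s\sqrt{q/p}\bigr)^p\bigl(1-s\sqrt{p/q}\bigr)^q
 =1-\frac{n-1}2s^2+O(s^3).
\]
The minimal surface equation becomes
\[
 r^2w''+(n-1)rw'+(n-1)w=O(r|w|_1^2).
\]
Put
\[
 Q(r)=r^{n-2}\bigl((rw'-\gamma_*w)^2+\omega^2w^2\bigr).
\]
This quantity is comparable to $r^n|w|_1^2$, and it is conserved by the linear
part of the equation. Hence $|Q'|\le Cr^{-1}|w|_1Q$. The factor $r^{-1}|w|_1$ is
integrable at infinity. By Gronwall's lemma, $Q$ has a finite limit $Q_\infty$,
which is positive unless $w\equiv0$ for large $r$. In the latter case $M=C$ by
($*$).

Finally, apply the first variation formula on $M^R$ to the position vector.
Evaluating $w$ at $r=R$, we get
\begin{align*}
 n|M^R|&=|Y|R^{n-1}\Lambda(w/R)\,\frac{R+ww'}{\sqrt{1+w'^2}}\\
 &=|Y|R^{n-1}\Bigl(R-\frac{n-1}{2R}w^2-\frac R2w'^2+ww'\Bigr)+O(R^n|w|_1^3).
\end{align*}
The error is $O(R^{-n/2+3\sigma})$. The last term of \eqref{ER} equals
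$-\frac12|Y|R^{n-1}ww'$ up to an error of the same size. Therefore
\[
 \cE_R(M)=-\frac{|Y|}{2n}R^{n-2}\bigl(R^2w'^2+(n-2)Rww'+(n-1)w^2\bigr)+o(1).
\]
The right side is $-\frac{|Y|}{2n}Q(R)+o(1)$. Hence
$\cE(M)=-|Y|Q_\infty/(2n)$. \qed

\section{Proof of Theorem \ref{T:LS}}\label{S:ineq}

\subsection{Comparison hypersurfaces}
For small $\tau\in\mathfrak k$, define a diffeomorphism of $S^{n+1}$ by
\[
 \Phi_\tau(y)=\exp\Bigl(\sum_z\zeta_z(y)\tau_z\Bigr)y .
\]
It is an isometry near $Z$, and it is the identity near the supports of $\psi$
and $\chi$. The graph of a function $u$ on $\Sigma'$ is the set of points
$x\cos u(x)+\nu(x)\sin u(x)$. Write the area of its image under $\Phi_\tau$ as
\[
 \int_{\Sigma'}F[\tau,u],\qquad F[\tau,u]=F(x,\tau,u,\nabla u).
\]
The functions $\zeta_z$ are constant on normal segments. Hence $F$ is real
analytic in $(\tau,u/r,\nabla u)$ near zero, uniformly in $x$, and so are its
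scale-invariant derivatives in $x$. Moreover, $F_\tau$ vanishes outside a
compact subset of $\Sigma'$.

Let $\cM(\tau,u)=F_u-\dv F_{\nabla u}$. It is an analytic map from a
neighbourhood of $0$ in $\mathfrak k\times\cC^2_{1+\beta}$ to
$\cC^0_{\beta-1}$. It vanishes at $0$, where its derivative is
$(\tau,u)\mapsto L(J_\tau+u)$. By Proposition \ref{P:lin} and the analytic
implicit function theorem, there is an analytic map
$\xi\mapsto(\tau_\xi,u_\xi,g(\xi))$, defined near $0\in\R^k$ and vanishing at
$0$, such that
\begin{equation}\label{family}
 \cM(\tau_\xi,u_\xi)=g(\xi)\cdot\chi,\qquad\int u_\xi\psi=\xi .
\end{equation}
The function
\[
 f(\xi)=\int_{\Sigma'}F[\tau_\xi,u_\xi]-|\Sigma|
\]
is analytic, and $f(0)=0$. Since $\Sigma$ is stationary, $\nabla f(0)=0$.

Let $\kappa>1$ be given by Lemma \ref{L:loj} for this pair $f,g$. Fix
\[
 \sigma\in(0,1/10]\ \text{ with }\ 1+\sigma<\kappa,\qquad
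 \gamma=\gamma_*+\sigma\in(\gamma_*,0).
\]
A small constant $\vep_0\in(0,\vep_1)$, depending on $\sigma$, will be fixed in
Claim \ref{Cl:decay}.

\subsection{The graphical radius}
Let $V_j\to\bC$ be a sequence of stationary integral varifolds in $B_3$ which
are cyclic mod $2$. We usually omit the index $j$. Constants do not depend on
$j$, and the symbol $o(\cdot)$ refers to $j\to\infty$. Put
\[
 \delta=\bigl(\Theta_V(1)-\Theta_V(-1)\bigr)^{1/2},\qquad
 E=\Theta_V(0)-|\Sigma| .
\]
Both quantities tend to zero.

By Allard's theorem, $\tilde V$ converges smoothly, with multiplicity one, to
$\R\times\Sigma$ on compact subsets of $[-1,1]\times(S^{n+1}\setminus Z)$. Let
$\xi$ be the integral against $\psi$ of its graph function at $t=0$, so that
$\xi\to0$. Put $\tau=\tau_\xi$, and let $\hat V$ be the image of $\tilde V$
under $\mathrm{id}\times\Phi_\tau^{-1}$.

The \emph{graphical radius} $\rho$ is the least $\rho\ge0$ with the following
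property. In the region
\[
 \{(t,y): r(y)>\rho,\ |t|<r(y)\},
\]
$\hat V$ is the multiplicity one graph of a function $u(t,x)$ satisfying
$r^{-1}|u|+|Du|\le\vep_0$. Here $D$ includes the derivative in $t$. By the
smooth convergence above, $\rho\to0$.

\begin{propo}\label{P:key}
Let $\lambda=\lambda_j>0$ satisfy $\lambda\to0$, $\lambda\ge\rho$ and
$\delta^{1+\sigma}\le\lambda^n$. Then
\[
 \limsup_{j\to\infty}\lambda^{-n}E\le0 .
\]
The inequality is strict if $\lambda=\rho$ for all $j$.
\end{propo}

It suffices to prove this along a subsequence of any given subsequence, so we
may pass to subsequences freely. We shall often use
\begin{equation}\label{delta}
 \delta\le\lambda^{n/(1+\sigma)}\le\lambda^{n-3/5}
 =o\bigl(\lambda^{(n+1)/2}\bigr).
\end{equation}

The function $u$ solves the Euler--Lagrange equation of
$\iint e^{(n+1)t}\tilde F$, where $\tilde F$ is the area integrand in
$\R\times S^{n+1}$. It has the form $\tilde F=F+u_t^2F_1$, with $F_1$ smooth in
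the same scale-invariant sense as $F$. Interior estimates give, for large $j$,
\begin{equation}\label{rough}
 r^{m-1}|D^mu|\le C_m\vep_0\quad\text{on }\{r\ge2\lambda,\ |t|\le r/2\}.
\end{equation}
After division by $e^{(n+1)t}$, the equation does not contain $t$ explicitly.
Thus $u_t$ solves its homogeneous linearization. Since $|u_t|\le C|\bn_t|$, we
have $\|u_t\|_{L^2}\le C\delta$ by \eqref{mono2}. Consequently, on the same
region,
\begin{equation}\label{ut}
 r^m|D^mu_t|\le C_m\,\delta\, r^{-(n+1)/2}.
\end{equation}
On a fixed compact subset of $\Sigma'$, this estimate holds for all
$|t|\le1/2$.

Write $u^0=u(0,\cdot)$ and $h=\cM(\tau,u^0)$. The equation expresses $h$ as a
combination of $u_t/r$ and $Du_t$ whose coefficients are bounded in the
scale-invariant norms. Hence
\begin{equation}\label{h}
 r^m|\nabla^mh|\le C_m\,\delta\, r^{-(n+3)/2}\quad\text{on }\{r\ge2\lambda\}.
\end{equation}
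Finally, put
\[
 v=u^0-u_\xi,\qquad a=\int v\chi,\qquad g=g(\xi).
\]
By the choice of $\xi$ we have $\int v\psi=0$. Let $\eta$ be a cut-off function
at scale $\lambda$, equal to $0$ for $r\le2\lambda$ and to $1$ for
$r\ge3\lambda$.

\subsection{Three estimates}

\begin{claim}\label{Cl:decay}
If $\vep_0$ is small enough, then
\[
 |v|_1\le C(\lambda/r)^{n/2-\sigma}\ \text{ on }\{r\ge2\lambda\},\qquad
 |a|+|g|\le C\lambda^{n/2-\sigma}.
\]
\end{claim}

\begin{proof}
Let $\bar L=\int_0^1D_u\cM(\tau,u_\xi+sv)\,ds$. By \eqref{family},
$\bar Lv=h-g\cdot\chi$. Therefore
\[
 L(\eta v)+g\cdot\chi=\eta h+[\bar L,\eta]v+(L-\bar L)(\eta v).
\]
We estimate the three terms on the right in $\cC^0_{\gamma-2}$. By \eqref{h} and
\eqref{delta}, the first has norm at most
$C\delta\lambda^{-1/2-\sigma}\le C\lambda^{n/2-\sigma}$. The second is supported
where $2\lambda\le r\le3\lambda$. By \eqref{rough}, its norm is at most
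$C\lambda^{1-\gamma}=C\lambda^{n/2-\sigma}$. The third has norm at most
$C(\vep_0+|\xi|)\|\eta v\|_{2,\gamma}$.

For small $\vep_0$, the last term is absorbed in \eqref{apriori}, and we obtain
$\|\eta v\|_{2,\gamma}+|g|\le C\lambda^{n/2-\sigma}$. On
$\{2\lambda\le r\le3\lambda\}$ the bound for $v$ follows from \eqref{rough}.
\end{proof}

\begin{claim}\label{Cl:red}
We have $f(\xi)+\frac12a\cdot g=o(\lambda^n)$.
\end{claim}

\begin{proof}
Fix a coordinate of $\xi$, and denote the derivative in this coordinate by a
dot. Then $\dot\tau$ is bounded, and $\dot u_\xi$ is bounded in
$\cC^2_{1+\beta}$. For a function $w$ on $\{r\ge2\lambda\}$, put
\[
 B(w)=\int F_\tau[\tau,w]\dot\tau+\int\cM(\tau,w)\,\eta\dot u_\xi .
\]
By \eqref{family}, $B(u_\xi)=\dot f$.

We first show that $B(u^0)=O(\delta)$. By \eqref{h}, the second integral is at
most $C\delta\int_0^1r^{(n-3)/2}dr$. For the first integral, consider the smooth
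vector field $X=\dot\Phi_{\tau}\circ\Phi_\tau^{-1}$ on $S^{n+1}$. It is a
Killing field near $\Phi_\tau(Z)$, so its tangential divergence vanishes there.
Let $\phi\in C_c^\infty(-\frac12,\frac12)$ have integral one. Then
\[
 \iint\phi(t)\,\tilde F_\tau\dot\tau=\int\phi(t)\dv_TX\,d\tilde V .
\]
Test \eqref{stat} with $\phi(t)X$, and note that
$\langle\nabla^Tt,X\rangle=-\bn_t\langle\bn,X\rangle$. This shows that the right
side is at most $C\int_{\{|t|<1\}}|\bn_t|\,d\|\tilde V\|\le C\delta$ in absolute
value. The integrand on the left is supported over a fixed compact subset of
$\Sigma'$. By \eqref{ut}, the left side differs from
$\int F_\tau[\tau,u^0]\dot\tau$ by $O(\delta)$. Hence $B(u^0)=O(\delta)$.

Next we expand $B$ around $u_\xi$. After an integration by parts, $B$ is the
integral of
\[
 F_\tau\dot\tau+F_u\,\eta\dot u_\xi+F_{\nabla u}\cdot\nabla(\eta\dot u_\xi).
\]
Since $|\eta\dot u_\xi|_1\le C$, Claim \ref{Cl:decay} bounds the quadratic
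remainder by
\[
 C\int_{\{r\ge2\lambda\}}|v|_1^2\le C\lambda^{n-2\sigma}\int_0^1r^{2\sigma-1}dr
 \le C\lambda^{n-2\sigma}.
\]
Let $L_\xi=D_u\cM(\tau,u_\xi)$. By the symmetry of the second variation and the
derivative of \eqref{family}, the linear term is
\[
 \int v\bigl(\cM_\tau\dot\tau+L_\xi(\eta\dot u_\xi)\bigr)
 =a\cdot\dot g+\int v\,[L_\xi,\eta]\dot u_\xi
 =a\cdot\dot g+O(\lambda^{n+\beta}).
\]
Thus $\dot f+a\cdot\dot g=O(\delta+\lambda^{n-2\sigma})$.

Now $n-2\sigma\ge n/(1+\sigma)$. By \eqref{delta} and Claim \ref{Cl:decay},
\[
 |\nabla_\xi(f+a\cdot g)|+|a|^2+|g|^2\le C\lambda^{n/(1+\sigma)} .
\]
The claim follows from Lemma \ref{L:loj}, because $\kappa>1+\sigma$.
\end{proof}

Next we extract the necks. For $z\in Z$, dilate $\hat V$ about $(0,z)$ by the
factor $\lambda^{-1}$, using normal coordinates. Recall that $\Phi_\tau$ is an
isometry near $z$. The dilations have locally bounded mass by monotonicity. A
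subsequence therefore converges to a stationary integral varifold in
$\R\times\R^{n+1}$ which is cyclic mod $2$. By \eqref{mono2} and \eqref{delta},
\[
 \lambda^{-(n+1)}\int_{\{|t|<1\}}\bn_t^2\,d\|\tilde V\|\to0 .
\]
Hence the limit is a product $\R\times M_z$.

Outside a compact set, $M_z$ is the multiplicity one graph over $C_z$ of the
limit $w_z$ of the rescalings of $u^0$. The convergence is smooth on
$\{r\ge3\}$. Since $|u_\xi|_1\le Cr^\beta$, the function $w_z$ is also the limit
of the rescalings of $v$. Claim \ref{Cl:decay} gives
$|w_z|_1\le Cr^{-n/2+\sigma}$. So Lemma \ref{L:neck} applies to $M_z$.

\begin{claim}\label{Cl:area}
There is $C$ such that, for each fixed large $R$,
\[
 \limsup_{j\to\infty}\lambda^{-n}E\le\sum_{z\in Z}\cE_R(M_z)+CR^{-n/2+3\sigma}.
\]
\end{claim}

\begin{proof}
By \eqref{mono1} and the monotonicity of $\Theta_V$,
\[
 \Theta_V(0)\le\lambda^{-1}\|\tilde V\|(\{0<t<\lambda\}).
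\]
Split the slab $\{0<t<\lambda\}$ into the images under
$\mathrm{id}\times\Phi_\tau$ of its parts $\{r\le R\lambda\}$ and
$\{r>R\lambda\}$. The first part contributes
$\lambda^n\sum_z|M_z^R|+o(\lambda^n)$ to the right side. Put
\[
 I(s)=\int_{\{r>R\lambda\}}F[\tau,u_\xi+sv],\qquad 0\le s\le1 .
\]
By \eqref{ut}, the second part contributes $I(1)$, up to an error of at most
\[
 C\int_{\{r>R\lambda\}}
 \bigl(\lambda\delta r^{-(n+3)/2}+\delta^2r^{-n-1}\bigr)
 \le C\bigl(\lambda\delta|\log\lambda|+\delta^2\lambda^{-1}\bigr).
\]
This is $o(\lambda^n)$ by \eqref{delta}. Hence
\begin{equation}\label{split}
 \Theta_V(0)\le I(1)+\lambda^n\sum_z|M_z^R|+o(\lambda^n).
\end{equation}

By the definition of $f$ and the bound $|u_\xi|_1\le Cr^\beta$,
\[
 I(0)=|\Sigma|+f(\xi)-\lambda^n\sum_z|C_z\cap B_R|+o(\lambda^n).
\]
Claim \ref{Cl:decay} gives
\[
 |I'''|\le C\int_{\{r>R\lambda\}}|v|_1^3\le C\lambda^nR^{-n/2+3\sigma}.
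\]
The trapezoidal rule therefore yields
\[
 I(1)=I(0)+\tfrac12\bigl(I'(0)+I'(1)\bigr)+O(\lambda^nR^{-n/2+3\sigma}).
\]
Integrating by parts, we find
\[
 I'(s)=\int_{\{r>R\lambda\}}\cM(\tau,u_\xi+sv)\,v
 -\int_{\{r=R\lambda\}}v\,F_{\nabla u}[\tau,u_\xi+sv]\cdot
 \frac{\nabla r}{|\nabla r|}.
\]

For $s=0$, the first integral is $a\cdot g$ by \eqref{family}. The second is
$o(\lambda^n)$, since $|F_{\nabla u}[\tau,u_\xi]|\le Cr^\beta$ near $Z$.

For $s=1$, the first integral is $\int hv$. By \eqref{h}, Claim \ref{Cl:decay}
and \eqref{delta}, it is $O(\delta\lambda^{(n-1)/2})=o(\lambda^n)$. The second
integral, divided by $\lambda^n$, converges to the sum over $z$ of the boundary
integrals in \eqref{ER}.

Inserting these facts in \eqref{split}, we obtain
\[
 E\le f(\xi)+\tfrac12a\cdot g+\lambda^n\sum_z\cE_R(M_z)
 +C\lambda^nR^{-n/2+3\sigma}+o(\lambda^n).
\]
It remains to apply Claim \ref{Cl:red}.
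\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{P:key}]
Let $R\to\infty$ in Claim \ref{Cl:area}. By Lemma \ref{L:neck},
\[
 \limsup_{j\to\infty}\lambda^{-n}E\le\sum_z\cE(M_z)\le0 ,
\]
and the sum vanishes only if $M_z=C_z$ for every $z$. Suppose that this is the
case. By Allard's theorem, $\hat V$ is then a graph in the region
$\{\lambda/2<r<2\lambda,\ |t|<r\}$, with $r^{-1}|u|+|Du|\to0$. Hence
$\rho\le\lambda/2$ for large $j$, which is impossible if $\lambda=\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:LS}]
If the theorem fails, there is a sequence $V_j\to\bC$ with
$E>\delta^{1+\sigma}$. In particular, $E>0$. Proposition \ref{P:key} applies
with $\lambda=\max\{\rho,E^{1/n}\}$. If $\lambda^n=E$ along a subsequence, it
gives $1\le0$. Otherwise $\lambda=\rho$ for large $j$, and it gives $E<0$. Both
are contradictions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:area}]
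The first assertion is Theorem \ref{T:LS} for the cone over $W$. For the second,
let $W_j\to\Sigma$ have area $|\Sigma|$. The cones over $W_j$ have $\delta=E=0$.
If $\rho>0$ along a subsequence, then Proposition \ref{P:key} with
$\lambda=\rho$ gives a contradiction. So $\rho=0$ for large $j$. Then $W_j$ is
the image under $\Phi_\tau$ of a small graph over all of $\Sigma'$, and its
singular set is $\Phi_\tau(Z)$.
\end{proof}

\section{Proof of Theorem \ref{T:uniq}}\label{S:uniq}

The argument is the usual one for deriving convergence from a
\L ojasiewicz inequality (cf.\ \cite{Si83}). Let $V_i$ be the dilation of $V$ by
$e^i$, and put
\[
 E_i=\Theta_V(-i)-|\Sigma|,\qquad D_i=E_{i-1}-E_{i+1}.
\]
Since $\bC$ is a tangent cone, $E_i$ decreases to $0$. Thus $D_i\le1$ for large
$i$. If moreover $V_i\in\cN$, then Theorem \ref{T:LS} gives
\begin{equation}\label{rec}
 E_{i-1}\le E_i+D_i\le2D_i^{(1+\sigma)/2}.
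\end{equation}
Let $\theta=\sigma/(1+\sigma)$. For such $i$ with $D_i>0$, concavity and
\eqref{rec} imply
\begin{equation}\label{tele}
 E_{i-1}^\theta-E_{i+1}^\theta\ge\theta D_iE_{i-1}^{\theta-1}
 \ge\frac\theta2\,D_i^{1/2}.
\end{equation}
The inequality between the outer terms is trivial if $D_i=0$.

Fix a non-negative $\phi\in C_c^\infty(0,1)$ of integral one. Define measures
$\mu_s$ on $S^{n+1}$ by
\[
 \mu_s(\varphi)=\int\phi(t+s)\varphi(y)(1-\bn_t^2)\,d\|\tilde V\| .
\]
Testing \eqref{stat} with $\phi(t+s)\varphi\,\partial_t$, we get
\[
 \frac d{ds}\mu_s(\varphi)=\int\phi(t+s)\,\bn_t
 \bigl(\langle\bn,\nabla\varphi\rangle-(n+1)\varphi\,\bn_t\bigr)\,d\|\tilde V\|.
\]
Let $\|\cdot\|_*$ be the norm dual to $C^1(S^{n+1})$. By \eqref{mono2},
\begin{equation}\label{drift}
 \|\mu_{i+1}-\mu_i\|_*\le CD_i^{1/2}.
\end{equation}

Every subsequence of $(V_i)$ has a further subsequence converging to a cone.
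Along it, $\mu_i$ converges to the weight measure of the link. An integral
varifold is determined by its weight measure. Denote that of $\Sigma$ by
$\mu_\Sigma$. It follows that there is $\vep>0$ such that, for large $i$,
\[
 \|\mu_i-\mu_\Sigma\|_*<\vep\quad\Longrightarrow\quad V_i\in\cN .
\]

Since $\bC$ is a tangent cone, there are arbitrarily large $i_0$ for which
$\|\mu_{i_0}-\mu_\Sigma\|_*$ is as small as we wish. As long as
$V_{i_0},\dots,V_i\in\cN$, \eqref{tele} and \eqref{drift} give
\[
 \|\mu_{i+1}-\mu_{i_0}\|_*\le CE_{i_0-1}^\theta .
\]
By induction, for a suitable $i_0$ we have $V_i\in\cN$ for all $i\ge i_0$. Then
$(\mu_i)$ is a Cauchy sequence, and its limit is $\mu_\Sigma$. Hence $\bC$ is
the only tangent cone.

Finally, \eqref{rec} now holds for all large $i$. It reads
$E_{i+1}\le E_{i-1}-(E_{i-1}/2)^{2/(1+\sigma)}$, and so
$E_i\le Ci^{-(1+\sigma)/(1-\sigma)}$. \qed

\appendix

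\section{Proof of Lemma \ref{L:loj}}\label{A:loj}

Choose a closed ball $\bar B$ about $0\in\R^k$ such that $f$ vanishes at all its
critical points in $\bar B$. This is possible by the classical gradient
inequality. Let $N(\xi,a)$ be the expression in large parentheses in the lemma.
For small $s>0$, put
\[
 m(s)=\max\bigl\{|f(\xi)+\tfrac12a\cdot g(\xi)|:\
 \xi\in\bar B,\ N(\xi,a)\le s^2\bigr\}.
\]
The maximum is taken over a non-empty compact set which depends subanalytically
on $s$. We may therefore choose a maximizer $(\xi(s),a(s))$ subanalytically. Its
components, and those of $g(s):=g(\xi(s))$, are convergent Puiseux series for
small $s$ (see \cite{DM}).

We have $|a(s)|\le s$ and $|g(s)|\le s$, and $\xi(s)$ is bounded. Hence there
are $\epsilon>0$ and $a_1,g_1\in\R^l$ such that
\[
 a=a_1s+O(s^{1+\epsilon}),\qquad g=g_1s+O(s^{1+\epsilon}),\qquad
 \xi'=O(s^{\epsilon-1}).
\]
The first two expansions may be differentiated. Now
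\[
 \frac d{ds}\Bigl(f+\frac12a\cdot g\Bigr)
 =\nabla_\xi(f+a\cdot g)\cdot\xi'+\frac12(a'\cdot g-a\cdot g').
\]
The first term on the right is $O(s^{1+\epsilon})$, because $N\le s^2$. So is
the second, because its terms of order $s$ cancel.

As $s\to0$, the point $\xi(s)$ tends to a critical point of $f$, and so
$f+\frac12a\cdot g\to0$. Integration gives $m(s)\le Cs^{2+\epsilon}$. The lemma
follows with $\kappa=1+\epsilon/2$. \qed

\section{Proof of Proposition \ref{P:ex}}\label{A:ex}

We use the reflection method of Lawson \cite{La}. For related periodic
hypersurfaces in $\R^4$, see Choe \& Hoppe \cite{CH} and Tkachev \cite{Tk}. Let
\[
 \Omega=\{x\in S^4:x_1,\dots,x_5\ge0\},\qquad
 \Gamma=\{x\in\Omega:x_1x_2x_3=0,\ x_4x_5=0\}.
\]
The set $\Gamma$ is the mod $2$ boundary of the union of the facets $\{x_4=0\}$
and $\{x_5=0\}$ of $\Omega$. Let $T$ be a flat chain mod $2$ of least mass with
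$\partial T=\Gamma$. The map $x\mapsto(|x_1|,\dots,|x_5|)$ is $1$-Lipschitz and
fixes $\Gamma$, so we may assume that $T$ lies in $\Omega$.

Away from $\Gamma$, the chain $T$ is a smooth hypersurface. It does not meet
$\partial\Omega\setminus\Gamma$. Otherwise, by the maximum principle, it would
contain a facet, and it would leave $\Omega$ across a face of that facet which
is not in $\Gamma$.

Let $W$ be the sum of the varifolds obtained from $T$ by changing the signs of
an even number of coordinates. By the reflection principle \cite{Al75}, $W$ is
stationary away from the edges of the orthants. Comparison shows that the mass
of $T$ in a ball of radius $s$ is $O(s^3)$. Hence $W$ is stationary across the
edges too.

Fix $y\in\Gamma$, and put $I=\{i\le3:y_i=0\}$ and $J=\{j\ge4:y_j=0\}$. Near $y$,
the set $\Gamma$ is a geodesic cone with vertex $y$. So $T$ has a tangent cone
$T'$ at $y$. It is minimizing, and it lies in
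$\{x_i\ge0\text{ for }i\in I\cup J\}$. There are three cases.

\emph{Case 1: $\#I=\#J=1$.} The cone $T'$ lies in a right-angled wedge. By
\cite[\S5]{Al75} it is a union of half-planes, and by minimality there is only
one. Hence $W$ has density one at $y$ and is smooth there.

\emph{Case 2: exactly one of $I,J$ is a singleton.} Say $J=\{4\}$ and $\#I\ge2$;
the other possibilities are treated in the same way. Then $T'$ has the same
boundary as
\[
 P=\{x_4=0,\ x_i\ge0\text{ for }i\in I\}.
\]
By the argument of Case 1, $T'$ is smooth up to the open faces of this boundary.
Put $\ell=\sum_{i\in I}x_i$, and let $\phi\ge0$ be a radial cut-off function.
The vector field $\phi\,(\ell e_4-x_4\nabla\ell)$ has zero tangential divergence
on any cone. Hence
\[
 \int_{\partial T'}\phi\,\ell\,\langle\eta,e_4\rangle=0,
\]
where $\eta$ is the inner conormal. Since $\langle\eta,e_4\rangle\ge0$, and
$\ell>0$ on the open faces, $T'$ is tangent to $\{x_4=0\}$ along them. By Hopf's
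lemma, $T'$ contains $P$. The remainder is a minimizing cycle contained in a
wedge, so it vanishes. The reflected copies of $P$ fill a hyperplane exactly
once. Again $W$ is smooth at $y$.

\emph{Case 3: $\#I=\#J=2$.} Then $y$ is $e_1$, $e_2$ or $e_3$; say $y=e_1$. The
arguments above apply to $T'$ away from its vertex. Thus the corresponding
tangent cone of $W$ has a smooth embedded link $Y$ of multiplicity one in the
unit sphere of $\R^4\ni(x_2,\dots,x_5)$. By Frankel's theorem, $Y$ is connected.

Put $z_1=x_2+\mathrm ix_4$ and $z_2=x_3+\mathrm ix_5$. On the part of $Y$ in the
positive orthant, consider
\[
 \vartheta=\arg z_1+\arg z_2 .
\]
This part is bounded by a geodesic quadrilateral. On its two closed sides
$\{x_2=x_5=0\}$ and $\{x_3=x_4=0\}$ we have $\vartheta=\pi/2$. The function
$\vartheta$ extends continuously to the other two sides, $\{z_1=0\}$ and
$\{z_2=0\}$, because $Y$ is smooth.

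The level sets of $\vartheta$ lie on the Clifford tori
$\{\operatorname{Im}(e^{-\mathrm ic}z_1z_2)=0\}$, each of which contains the
latter two sides. Suppose that $\vartheta$ has an extremal value $c\ne\pi/2$.
The maximum principle, or Hopf's lemma on one of these two sides, shows that $Y$
is the corresponding torus. But that torus does not contain the side
$\{x_2=x_5=0\}$. Hence $\vartheta\equiv\pi/2$, and $Y=\{x_2x_3=x_4x_5\}$. The
cone over $Y$ is congruent to $C_{1,1}$.

The support of $W$ therefore satisfies (H) with
$Z=\{\pm e_1,\pm e_2,\pm e_3\}$. \qed

\begin{thebibliography}{99}

\bibitem{AS} D.~Adams and L.~Simon, Rates of asymptotic convergence near
isolated singularities of geometric extrema, Indiana Univ. Math. J. 37 (1988).

\bibitem{Al72} W.~K.~Allard, On the first variation of a varifold, Ann. of Math.
95 (1972).

\bibitem{Al75} W.~K.~Allard, On the first variation of a varifold: boundary
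behavior, Ann. of Math. 101 (1975).

\bibitem{AA} W.~K.~Allard and F.~J.~Almgren, On the radial behavior of minimal
surfaces and the uniqueness of their tangent cones, Ann. of Math. 113 (1981).

\bibitem{CLW} A.~Carlotto, Y.~Li and Z.~Wang, Non-persistence of strongly
isolated singularities, and geometric applications, arXiv:2411.12677.

\bibitem{CH} J.~Choe and J.~Hoppe, Higher dimensional Schwarz's surfaces and
Scherk's surfaces, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{CL} T.~C.~Collins and Y.~Li, Uniqueness of some cylindrical tangent
cones to special Lagrangians, Geom. Funct. Anal. 33 (2023).

\bibitem{DM} L.~van den Dries and C.~Miller, Geometric categories and o-minimal
structures, Duke Math. J. 84 (1996).

\bibitem{FTW} B.~Firester, R.~Tsiamis and Y.~Wang, Uniqueness of cylindrical
tangent cones $C_{p,q}\times\R$, arXiv:2507.22373.

\bibitem{HHW} R.~Haslhofer, O.~Hershkovits and B.~White, Moving plane method for
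varifolds and applications, Amer. J. Math. 145 (2023); arXiv:2003.01505.

\bibitem{Hs} W.-Y.~Hsiang, Minimal cones and the spherical Bernstein problem, I,
Ann. of Math. 118 (1983).

\bibitem{HZ} Y.~Huang and X.~Zhao, Cylindrical Simons cones at singular points
and at infinity, arXiv:2612.29313.

\bibitem{La} H.~B.~Lawson, Complete minimal surfaces in $S^3$, Ann. of Math. 92
(1970).

\bibitem{Li} Y.~Li, Uniqueness of tangent cones with immersed special Legendrian
links, arXiv:2610.10790.

\bibitem{Lihn} Z.~Lihn, Uniqueness of the tangent cone $C_{3,3}\times\R^k$,
arXiv:2612.27715.

\bibitem{LM} R.~B.~Lockhart and R.~C.~McOwen, Elliptic differential operators on
noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12 (1985).

\bibitem{Ma} L.~Mazet, Minimal hypersurfaces asymptotic to Simons cones,
J. Inst. Math. Jussieu 16 (2017).

\bibitem{MP} V.~G.~Maz'ya and B.~A.~Plamenevski\u\i, Estimates in $L_p$ and in
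H\"older classes and the Miranda--Agmon maximum principle for solutions of
elliptic boundary value problems in domains with singular points on the
boundary, Math. Nachr. 81 (1978).

\bibitem{Si83} L.~Simon, Asymptotics for a class of non-linear evolution
equations, with applications to geometric problems, Ann. of Math. 118 (1983).

\bibitem{Si93} L.~Simon, Cylindrical tangent cones and the singular set of
minimal submanifolds, J. Differential Geom. 38 (1993).

\bibitem{Si94} L.~Simon, Uniqueness of some cylindrical tangent cones, Comm.
Anal. Geom. 2 (1994).

\bibitem{Sz} G.~Sz\'ekelyhidi, Uniqueness of certain cylindrical tangent cones,
arXiv:2012.02065.

\bibitem{Tk} V.~G.~Tkachev, A periodic minimal hypersurface in Euclidean 4-space
with Clifford cone singularities, arXiv:2610.37453.

\bibitem{Wh} B.~White, Currents and flat chains associated to varifolds, with an
application to mean curvature flow, Duke Math. J. 148 (2009).

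\end{thebibliography}

\end{document}
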